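\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{notation*}{Notation}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\Vert#1\Vert}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\Leb}{\mathrm{Leb}}
\newcommand{\vol}{\mathrm{vol}}
\DeclareMathOperator{\dist}{dist}
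\DeclareMathOperator{\diam}{diam}
\newcommand{\pf}{\noindent\textsc{Proof.} }
\newcommand{\proofof}[1]{\noindent\textsc{Proof of #1.} }
\renewcommand{\qed}{\hfill{\small Q.E.D.}\par\medskip}

\begin{document}

\title{\textbf{The optimal cohomological annulus for Ruelle-Pollicott resonances and the speed of mixing of Anosov diffeomorphisms}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study correlations of Anosov diffeomorphisms with respect to the measure of maximal entropy. Galli proved that, for smooth transitive maps, the resonances of modulus larger than the worst contraction rate $\lambda^{-1}$ come from de Rham cohomology. We lower this threshold to a number $\theta\le\lambda^{-1}$ given by a subadditive pressure, for all $C^1$ Anosov diffeomorphisms and Lipschitz observables. We then show that $\theta$ is optimal: in every homotopy class of Anosov diffeomorphisms of a torus, and over the whole range of values of $\theta$, there are real-analytic maps with non-cohomological resonances arbitrarily close to the circle of radius $\theta$. In dimension at least three, the resonances of each homotopy class are dense in the unit disc. Hence the topological bound on the speed of mixing known on the 2-torus has no analogue on any torus of higher dimension.
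\end{abstract}

\section{Introduction}

A topologically transitive Anosov diffeomorphism $f$ of a closed manifold $M$ carries exactly one measure of maximal entropy, the Bowen-Margulis measure $\mu_{BM}$, and H\"older observables decorrelate exponentially fast with respect to it \cite{bowen}. When the map and the observables are $C^\infty$, anisotropic Banach spaces give much more \cite{GL06,GL08,BT}. Up to an arbitrarily small exponential error, the correlation function $\int\phi(\psi\circ f^n)\,d\mu_{BM}$ is then a finite sum of terms $\xi^nn^kc(\phi,\psi)$. The numbers $\xi$ are the Ruelle-Pollicott resonances. The general theory does not say where they are. On the 2-torus, however, the topological entropy $h$ alone forces a large gap, as shown by V.~Baladi, by G.~Forni, and by O.~Butterley, N.~Kiamari and C.~Liverani.

\begin{theorem}[\cite{baladi,forni,BKL}]\label{thm_2torus}
A $C^\infty$ Anosov diffeomorphism of $\T^2$ has no resonance of modulus larger than $e^{-h}$, apart from $1$.
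\end{theorem}

In arbitrary dimension, the best general result we know of is due to D.~Galli. In its statement $d_s$ is the stable dimension, $\lambda>1$ is a uniform rate of expansion and contraction, and the invariant bundles carry orientations preserved by $f$.

\begin{theorem}[{\cite[Theorem 2.1]{galli}}]\label{thm_galli}
Let $f$ be a $C^\infty$ transitive Anosov diffeomorphism, and let $\Lambda_1=e^h,\Lambda_2,\dots,\Lambda_m$ be its eigenvalues on $H^{d_s}_{dR}(M)$ of modulus larger than $\lambda^{-1}e^h$. For smooth observables,
$$\int\phi(\psi\circ f^n)\,d\mu_{BM}=\mu_{BM}(\phi)\mu_{BM}(\psi)+\sum_{i=2}^m\sum_{k=0}^{N_i-1}(\Lambda_ie^{-h})^nn^kc_{i,k}(\phi,\psi)+O(\lambda^{-n}),$$
where the $c_{i,k}$ are finite-rank bilinear forms.
\end{theorem}

The constant $\lambda$ can be spoiled by a single periodic orbit, so Theorem \ref{thm_galli} does not contain Theorem \ref{thm_2torus}. This leaves two questions. What is the right inner radius of the annulus in which resonances are cohomological? Is there, in higher dimension, a gap which depends only on the homotopy class? We answer both.

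For an ergodic measure $\nu$, let $h_\nu$ be its entropy and $\chi(\nu)$ the smallest absolute value of its Lyapunov exponents. Define
\begin{equation}\label{eq_theta}
\theta(f)=\exp\Big(\sup_{\nu\text{ ergodic}}\big(h_\nu-\chi(\nu)\big)-h\Big).
\end{equation}
We always have $\theta\le\lambda^{-1}$, and $\theta=e^{-h}$ on $\T^2$. Our first main result, Theorem \ref{thm_main}, gives the expansion of Theorem \ref{thm_galli} with all the eigenvalues of modulus larger than $\theta e^h$, and with an error $O(r^n)$ for every $r>\theta$. It holds for $C^1$ maps and Lipschitz observables, and needs neither transitivity nor orientability. On tori and infranilmanifolds no cohomological term survives except the trivial one, so correlations decay at any rate $r>\theta$ (Corollary \ref{cor_nil}).

Our second main result, Theorem \ref{thm_sharp}, shows that $\theta$ cannot be replaced by a smaller continuous function of $\theta$ and $\lambda$, even within a fixed homotopy class. It also gives a negative answer to the second question. The closure of the set of nontrivial resonances in a homotopy class of Anosov diffeomorphisms of $\T^d$ is the disc of radius $e^{-h}$ if $d=2$, and the whole unit disc if $d\ge3$ (Corollary \ref{cor_dichotomy}).

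Let us indicate the closest earlier work. Cohomological resonances were found for linear pseudo-Anosov maps in \cite{FGL}. Forni \cite{forni} treated nonlinear maps of surfaces and $C^1$ observables by comparing long unstable curves with closed currents. Our proof of Theorem \ref{thm_main} follows this point of view and uses no anisotropic space. Related ideas appear in complex dynamics \cite{DS}. The principle that the error is governed by forms of degree $d_s\pm1$ comes from \cite{BKL,galli}. That the growth of these forms should be measured by a pressure is suggested by the variational bounds of \cite{BT} and by the work of T.~Humbert \cite{humbert3,humbert}, who identified the first resonance on forms of the relevant degree for smooth maps with an additional dominated splitting.

As for examples, nontrivial resonances of the SRB measure were produced in \cite{adam,SBJ,PS,jezequel}, by perturbation arguments or from Blaschke products. Our construction is of a different kind. We build a smooth \emph{non-invertible} map with an exactly computable correlation function, and approximate it by Anosov diffeomorphisms. The resonances persist by the Keller-Liverani theorem \cite{KL}, applied on spaces modelled on those of \cite{GL06,BL}.

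Section \ref{sec_setup} contains the precise statements. In Section \ref{sec_intersections} we count intersections of stable and unstable leaves by means of Hodge theory. Section \ref{sec_construction} describes the examples, and Section \ref{sec_stability} proves the stability of their resonances. The main results are deduced in Section \ref{sec_proofs}. Two technical lemmas are proved in Appendix \ref{appendix}.

\begin{notation*}
The letter $C$ stands for a positive constant whose value may vary from one occurrence to the next. It does not depend on the time $n$; constants that do are written $C_n$. We write $\dd$ for the exterior derivative and $d$ for the dimension.
\end{notation*}

\section{Setup and results}\label{sec_setup}

Let $M$ be a closed connected $C^\infty$ Riemannian manifold of dimension $d$. Let $f\colon M\to M$ be a $C^1$ Anosov diffeomorphism with topological entropy $h$ and splitting $TM=E^s\oplus E^u$, of dimensions $d_s$ and $d_u$. Set
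$$w_n^s(x)=\norm{D_xf^n|_{E^s}},\qquad w_n^u(x)=\norm{(D_xf^n|_{E^u})^{-1}},\qquad w_n=w_n^s+w_n^u.$$
Let $\lambda(f)$ be the supremum of the numbers $\lambda$ such that $w_n\le C\lambda^{-n}$, and let $\theta(f)$ be given by \eqref{eq_theta}. Since $h_\nu\le h$ and $\chi(\nu)\ge\log\lambda(f)$, we have $\theta(f)\le\lambda(f)^{-1}<1$. For a hyperbolic automorphism $A$ of a torus or of a nilmanifold, both $\theta$ and $\lambda^{-1}$ are equal to
$$\theta_A=\max\big\{\min(|a|,|a|^{-1}):\ a\text{ is an eigenvalue of }A\big\}\ge e^{-h}.$$

Let $\mathfrak o_s$ and $\mathfrak o_u$ be the orientation bundles of $E^s$ and $E^u$, regarded as flat complex line bundles. The map $f$ acts on them through $Df$. We denote by $f_\#$ the action of the pushforward $f_*$ on
$$H=H^{d_s}_{dR}(M;\mathfrak o_s).$$
If $E^s$ has an orientation preserved by $f$, this is the usual action on $H^{d_s}_{dR}(M)$.

For transitive $f$, we call $\xi\neq0$ a \emph{resonance} if, for some $\phi,\psi\in C^\infty(M)$ and some $r<|\xi|$, the function
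$$G(z)=\sum_{n\ge0}z^{-n-1}\int\phi(\psi\circ f^n)\,d\mu_{BM}$$
extends meromorphically to $\{|z|>r\}$ with a pole at $\xi$. Thus a resonance is required to appear in an actual correlation function.

\subsection{Statement of the results}

\begin{theorem}\label{thm_main}
Let $f$ be a $C^1$ Anosov diffeomorphism of $M$ and let $\mu$ be a measure of maximal entropy. Let $\Lambda_1,\dots,\Lambda_m$ be the distinct eigenvalues of $f_\#$ on $H$ with $|\Lambda_i|>\theta(f)e^h$, and let $N_i$ be the size of the largest Jordan block of $\Lambda_i$. There are bounded finite-rank bilinear forms $c_{i,k}$ on $\Lip(M)$ such that, for every $r>\theta(f)$, all $n\ge0$ and all $\phi,\psi\in\Lip(M)$,
$$\left|\int_M\phi(\psi\circ f^n)\,d\mu-\sum_{i=1}^m\sum_{k=0}^{N_i-1}(\Lambda_ie^{-h})^nn^kc_{i,k}(\phi,\psi)\right|\le C_r\,r^n\norm{\phi}_{\Lip}\norm{\psi}_{\Lip}.$$
If $f$ is transitive, the terms with $|\Lambda_i|\ge e^h$ add up to $\mu(\phi)\mu(\psi)$.
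\end{theorem}

By the theorem of Franks and Manning \cite{franks,manning}, the next corollary applies to every Anosov diffeomorphism of a torus or of an infranilmanifold.

\begin{corollary}\label{cor_nil}
Let $f$ be a $C^1$ Anosov diffeomorphism. Assume that a lift of $f$ to a finite cover is topologically conjugate to a hyperbolic automorphism $A$ of a nilmanifold. Then $\theta_A\le\theta(f)$ and, for every $r>\theta(f)$,
$$\left|\int_M\phi(\psi\circ f^n)\,d\mu_{BM}-\mu_{BM}(\phi)\mu_{BM}(\psi)\right|\le C_r\,r^n\norm{\phi}_{\Lip}\norm{\psi}_{\Lip}.$$
If $M=\T^2$, then $\theta(f)=e^{-h}$.
\end{corollary}

We now turn to optimality.

\begin{theorem}\label{thm_sharp}
Let $A$ be a hyperbolic automorphism of $\T^d$ with entropy $h$. Let $\tau\in(0,1)$ and $\zeta\in\C$ satisfy $\tau e^{-h}\le|\zeta|\le\tau$. If $d=2$, assume also that $|\zeta|<e^{-h}$. Then there are real-analytic Anosov diffeomorphisms $f_k$, homotopic to $A$, and resonances $\zeta_k$ of $f_k$, such that
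$$\zeta_k\to\zeta,\qquad\theta(f_k)\to\max\{|\zeta|,\theta_A\},\qquad\lambda(f_k)^{-1}\to\max\{\tau,\theta_A\}.$$
Moreover, the Bowen-Margulis measure of $f_k$ satisfies $e^{-\chi(\mu_{BM})}\le\theta_A$.
\end{theorem}

In the homotopy class of $A$ we know that $\theta_A\le\theta\le\lambda^{-1}<1$. For $d\ge3$, Theorem \ref{thm_sharp} says that every pair $(\theta,\lambda)$ allowed by these inequalities is approximated by maps with a resonance near any prescribed point of the circle $|z|=\theta$. The last assertion shows that the supremum in \eqref{eq_theta} cannot be replaced by its value at $\nu=\mu_{BM}$.

\begin{corollary}\label{cor_dichotomy}
Let $A$ be a hyperbolic automorphism of $\T^d$. Consider the set of all resonances $\xi\ne1$ of all $C^\infty$ Anosov diffeomorphisms homotopic to $A$. Its closure is $\{|z|\le e^{-h}\}$ if $d=2$, and $\{|z|\le1\}$ if $d\ge3$.
\end{corollary}

\begin{remark}
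The supremum in \eqref{eq_theta} is attained, by upper semicontinuity. Hence, for transitive $f$, we have $\theta<\lambda^{-1}$ unless $\chi(\mu_{BM})=\log\lambda$.

For a concrete comparison, assume that the weakest expanding and the weakest contracting eigenvalues of $A\in GL_d(\Z)$ are simple, and that each is the only eigenvalue of its modulus. Let $f\in C^\infty$ be $C^1$-close to $A$. If $d_u\ge2$, Humbert \cite[Theorem 1.2]{humbert} proves that the pressure of $-\log\norm{Df|_{E^c}}$, where $E^c$ is the weak unstable line field, is the same as for $A$. If $d_u=1$, the pressure of $-\log\norm{Df|_{E^u}}$ is zero. Applying this to $f^{\pm2}$ gives $\theta(f)=\theta_A$. So Corollary \ref{cor_nil} gives a topological rate near $A$, whereas $\lambda(f)^{-1}>\theta_A$ as soon as one periodic orbit is less hyperbolic than $A$.
\end{remark}

\begin{remark}
Optimality refers to homotopy classes and not to individual maps: linear maps have no nontrivial resonance. We do not treat the endpoint $r=\theta(f)$, which on $\T^2$ is known for smooth maps and observables, even with a slightly better rate depending on $f$ \cite{baladi,BKL}. As in Theorem \ref{thm_galli}, we do not assert that the forms $c_{i,k}$ are nonzero.
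\end{remark}

\section{Intersections of leaves and de Rham cohomology}\label{sec_intersections}

Throughout this section $f$ is a $C^1$ Anosov diffeomorphism and $R>\theta(f)e^h$. We use an adapted metric, so that $w_1^s,w_1^u<1$.

\subsection{Local charts and families of leaves}

Let $\mathcal C^u=\{v^s+v^u:|v^s|\le|v^u|/2\}$ be the unstable cone field, and define $\mathcal C^s$ symmetrically. Given $\delta>0$, we call a Borel set $V\subset M$ a \emph{$u$-set} if $\diam V\le\delta$ and $\exp_x^{-1}y\in\mathcal C^u_x$ for all $x,y\in V$. We define \emph{$s$-sets} in the same way. Let $\vol_k$ be the $k$-dimensional Hausdorff measure. The next lemma is proved in Appendix \ref{appendix}.

\begin{lemma}\label{lem_sets}
The following holds if $\delta$ is small enough.
\begin{enumerate}
\item If $V$ is a $u$-set and $\diam f(V)\le\delta$, then $f(V)$ is a $u$-set. The same is true for $s$-sets and $f^{-1}$.
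\item For every $u$-set $V$ and every $s$-set $V'$, we have $\vol_{d_u}(V)+\vol_{d_s}(V')\le C$ and
$$\int_V\int_{V'}\dist(x,y)^{1-d}\,d\vol_{d_s}(y)\,d\vol_{d_u}(x)\le C.$$
\end{enumerate}
\end{lemma}

We fix such a $\delta$. The number $\theta$ enters only through the following lemma.

\begin{lemma}\label{lem_partition}
For each $n\ge0$ there is a finite Borel partition $\cP_n$ of $M$ such that $\diam f^j(P)\le\delta$ for $P\in\cP_n$ and $0\le j\le n$, and
$$\sum_{P\in\cP_n}\sup_Pw_n\le CR^n.$$
\end{lemma}

\pf Let $\dist_n(x,y)=\max_{0\le j\le n}\dist(f^jx,f^jy)$. For $\star=s,u$, the functions $w^\star_n$ are continuous and positive, and $w^\star_{n+k}\le w_n^\star\cdot w_k^\star\circ f^n$. For such sequences the subadditive variational principle \cite{CFH} states that
$$\sup_{\eta>0}\limsup_{n\to\infty}\frac1n\log\sup_E\sum_{x\in E}w_n^\star(x)=\sup_\nu\Big(h_\nu+\lim_{n\to\infty}\frac1n\int\log w_n^\star\,d\nu\Big),$$
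where $E$ ranges over the sets that are $\eta$-separated for $\dist_n$, and $\nu$ over invariant probability measures. By ergodic decomposition, the right-hand side is at most $\log(\theta e^h)$.

Choose $x_1$ maximizing $w_n$, and let $P_1$ be the open $\dist_n$-ball of radius $\delta/2$ about $x_1$. Choose $x_2$ maximizing $w_n$ on $M\setminus P_1$, let $P_2$ be the part of the ball about $x_2$ outside $P_1$, and continue. The points $x_i$ are $\delta/2$-separated, so the process stops, and $\sup_{P_i}w_n=w_n(x_i)$. \qed

Given $z\in M$, use the exponential map to identify a neighborhood of $z$ with a small open box in $E^s_z\times E^u_z$, with coordinates $(x,y)$. We call it a \emph{chart}. The local unstable manifold of any point close enough to $z$ crosses the chart as a $C^1$ graph $W=\{x=g(y)\}$ of slope at most $1/4$. We call it an \emph{unstable leaf} of the chart. If the chart is small, the translates $W_t=\{x=g(y)+t\}$ are $u$-sets for all small $t$. \emph{Stable leaves} are defined likewise.

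\subsection{Hodge decomposition and counting of intersections}

Fix two charts. Let $W$ be an unstable leaf of the first and $W'$ a stable leaf of the second. Let $\phi$ and $\psi$ be Lipschitz functions with compact support in the first and in the second chart, respectively. By transversality, the sum
$$I_n(W,W')=\sum_{x\in W\cap f^{-n}W'}\phi(x)\psi(f^nx)$$
has finitely many nonzero terms.

\begin{proposition}\label{prop_count}
There are vectors $u_j=u_j(W,\phi)\in H$ and covectors $v_k=v_k(W',\psi)\in H^*$, for $j,k\ge0$, with $|u_j|\le CR^j\norm{\phi}_{\Lip}$ and $|v_k|\le CR^k\norm{\psi}_{\Lip}$, such that
$$\Big|I_n(W,W')-\sum_{j+k+l=n}v_k(f_\#^lu_j)\Big|\le C(n+1)R^n\norm{\phi}_{\Lip}\norm{\psi}_{\Lip}.$$
They are linear in the observables, measurable in the leaves and independent of $R$. The constant $C$ does not depend on the leaves or on the observables.
\end{proposition}

\pf Assume first that $\phi$ and $\psi$ are smooth, with Lipschitz norms at most $1$.

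\smallskip
\noindent\textit{STEP 1: From leaves to forms.}
Let $\pi(x,y)=x-g(y)$, so that $W_t=\pi^{-1}(t)$. Let $\rho$ be a smooth probability density supported near $t=0$, and set
$$\alpha=\phi\,\pi^*(\rho(t)\,dt).$$
Orienting $E^s$ by means of $D\pi|_{E^s}$, we regard $\alpha$ as a continuous $d_s$-form on $M$ with values in $\mathfrak o_s$. Its distributional derivative is $\dd\alpha=\dd\phi\wedge\pi^*(\rho\,dt)$, as one sees by approximating $\pi$ in $C^1$. In the same way $W'$ gives a $d_u$-form $\beta=\psi\,\pi'^*(\rho'(t')\,dt')$ with values in $\mathfrak o_u$. Write
$$F=f_*,\qquad\alpha_j=F^j\alpha,\qquad\beta_k=F^{-k}\beta.$$

Since $\mathfrak o_s\otimes\mathfrak o_u$ is the orientation bundle of $M$, the pairing $\langle\omega,\omega'\rangle=\int_M\omega\wedge\omega'$ is well defined and $F$-invariant. The fibers of $\pi\circ f^{-n}$ are tangent to $\mathcal C^u$ and those of $\pi'$ to $\mathcal C^s$. Hence $(\pi\circ f^{-n},\pi')$ is a local diffeomorphism. Its Jacobian is positive for our orientations, because $\det(\id-LL')>0$ when $\norm L,\norm{L'}\le1/2$. Changing variables, we get
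\begin{equation}\label{eq_pairing}
\langle\alpha_n,\beta\rangle=\iint I_n(W_t,W'_{t'})\,\rho(t)\rho'(t')\,dt\,dt',
\end{equation}
and $I_n(W_t,W'_{t'})$ is continuous in $(t,t')$.

\smallskip
\noindent\textit{STEP 2: The size of the exterior derivatives.}
For $v\in\mathcal C^u_x$ we have $|v|\le Cw_j^u(x)|D_xf^jv|$. So the derivative of $\phi\circ f^{-j}$ along $f^jW_t$ is at most $Cw_j(x)$ at the point $f^jx$. Only this tangential derivative contributes to $\dd\alpha_j$. The coarea formula for $\pi\circ f^{-j}$ gives the inequality of measures
$$|\dd\alpha_j|\,\vol_d\le C\int\sum_{P\in\cP_j}\big(\sup_Pw_j\big)\,\vol_{d_u}|_{f^j(P\cap W_t)}\ \rho(t)\,dt.$$
Symmetrically,
$$|\dd\beta_k|\,\vol_d\le C\int\sum_{P\in\cP_k}\big(\sup_Pw_k\big)\,\vol_{d_s}|_{P\cap f^{-k}W'_{t'}}\ \rho'(t')\,dt'.$$
By the first part of Lemma \ref{lem_sets}, the sets appearing here are $u$-sets and $s$-sets, respectively. Also $|\alpha|\,\vol_d\le\int\vol_{d_u}|_{W_t}\,\rho(t)\,dt$, and similarly for $\beta$. Define
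$$\cE(\omega,\omega')=\iint|\omega(x)|\,|\omega'(y)|\,\dist(x,y)^{1-d}\,d\vol_d(x)\,d\vol_d(y).$$
Lemmas \ref{lem_sets} and \ref{lem_partition} give, with constants independent of $\rho$ and $\rho'$,
\begin{equation}\label{eq_energy}
\begin{gathered}
\norm\alpha_{L^1}+\norm\beta_{L^1}\le C,\qquad\norm{\dd\alpha_j}_{L^1}+\norm{\dd\beta_j}_{L^1}\le CR^j,\\
\cE(\dd\alpha_j,\beta)+\cE(\alpha,\dd\beta_j)\le CR^j,\qquad\cE(\dd\alpha_j,\dd\beta_k)\le CR^{j+k}.
\end{gathered}
\end{equation}

\smallskip
\noindent\textit{STEP 3: The Hodge decomposition.}
We work with forms $\omega\in L^2$ such that $\dd\omega\in L^2$. Smooth forms are dense in this space, so Stokes' formula holds on it, and $F$ preserves it and commutes with $\dd$. Let $\Pi$ be the projection onto harmonic forms, and let $Q$ be the Green operator of the Hodge Laplacian followed by $\dd^*$. Then
$$\id=\Pi+\dd Q+Q\dd,\qquad Q\Pi=\Pi Q=Q^2=\Pi\dd=0.$$
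We identify $H$ with the space of harmonic forms, so that $f_\#=\Pi F$.

The operator $Q$ is pseudodifferential of order $-1$. Its kernel is therefore smooth off the diagonal and bounded by $C\dist(x,y)^{1-d}$. In particular $Q$ and its transpose are bounded on $L^1$ and send bounded forms to continuous ones. The kernel of $FQF^{-1}$ obeys the same bound, because $f$ is bi-Lipschitz. So does the kernel of $Q'=QFQF^{-1}$, because in the composition integral one of the two distances is at least $\dist(x,y)/2$.

Set $a_j=\Pi\alpha_j$ and $\widetilde\alpha_j=a_j+Q\dd\alpha_j=\alpha_j-\dd Q\alpha_j$. The form $F\widetilde\alpha_j-\widetilde\alpha_{j+1}$ is exact, so it is killed by $\Pi$ and fixed by $\dd Q$. Since $Q\widetilde\alpha_{j+1}=0$, this means that
\begin{equation}\label{eq_recursion}
a_{j+1}=f_\#a_j+\Pi FQ\dd\alpha_j,\qquad F\widetilde\alpha_j-\widetilde\alpha_{j+1}=\dd QF\widetilde\alpha_j.
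\end{equation}
Summing the second identity telescopically,
$$\alpha_n=\widetilde\alpha_n+F^n\dd Q\alpha+\sum_{j=0}^{n-1}F^{n-1-j}\dd QF\widetilde\alpha_j.$$
Note that $QF\widetilde\alpha_j=QFa_j+Q'\dd\alpha_{j+1}$. We pair with $\beta$ and integrate by parts. With $\varsigma=(-1)^{d_s}$,
\begin{align*}
\langle\alpha_n,\beta\rangle={}&\langle a_n,\beta\rangle+\varsigma\sum_{j=0}^{n-1}\langle QFa_j,\dd\beta_{n-1-j}\rangle\\
&+\langle Q\dd\alpha_n,\beta\rangle+\varsigma\langle Q\alpha,\dd\beta_n\rangle+\varsigma\sum_{j=0}^{n-1}\langle Q'\dd\alpha_{j+1},\dd\beta_{n-1-j}\rangle.
\end{align*}
By \eqref{eq_energy}, the second line is bounded by $C(n+1)R^n$. For $a\in H$, define
\begin{gather*}
u_0=\Pi\alpha,\qquad u_{j+1}=\Pi FQ\dd\alpha_j,\\
v_0(a)=\langle a,\beta\rangle,\qquad v_{k+1}(a)=\varsigma\langle QFa,\dd\beta_k\rangle.
\end{gather*}
Then $|u_j|+|v_j|\le CR^j$ by \eqref{eq_energy}, and $a_n=\sum_{j+l=n}f_\#^lu_j$ by \eqref{eq_recursion}. The first line above is therefore
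$$\sum_{k=0}^nv_k(a_{n-k})=\sum_{j+k+l=n}v_k(f_\#^lu_j).$$

\smallskip
\noindent\textit{STEP 4: Passing to the limit.}
The coordinates of $u_0$ and $u_{j+1}$ are averages, with respect to $\rho(t)\,dt$, of integrals
$$\int_{W_t}\phi\,\omega\qquad\text{and}\qquad\int_{f^jW_t}\dd(\phi\circ f^{-j})\wedge\omega',$$
where $\omega$ and $\omega'$ are fixed continuous forms. As $\rho$ concentrates at $0$, they converge to the same integrals with $t=0$, which depend continuously on the leaf. The same is true of the $v_k$. Together with \eqref{eq_pairing}, this proves the proposition for smooth observables.

A Lipschitz $\phi$ is a uniform limit of smooth functions supported in the chart, with Lipschitz norms at most $C\norm\phi_{\Lip}$. Their derivatives along $W$ converge weakly-$*$ in $L^\infty(W)$, so the above integrals converge to those of $\phi$. The same holds for $\psi$, and the estimates pass to the limit. \qed

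\section{Anosov diffeomorphisms with prescribed resonances}\label{sec_construction}

Let $A$, $\tau$ and $\zeta$ be as in Theorem \ref{thm_sharp}. From now on $\R^d=E^s\oplus E^u$ is the splitting of $A=A_s\oplus A_u$, with coordinates $(x,y)$. None of the quantities in the theorem changes when a map is replaced by its inverse. We may therefore assume that $d_s\ge2$ if $d\ge3$.

Fix $b\in(\theta_A,1)$ and Euclidean norms on $E^s$ and $E^u$ such that $\norm{A_s},\norm{A_u^{-1}}\le b$. On $\R^d$ we use the maximum of the two norms. We normalize $dx\,dy$ to be the Haar measure $\Leb$. Note that $|\det A_u|=e^h$.

\subsection{Return branches}

Define $c\in(0,1)$ by $c^{4d}=9/10$. Fix a smooth nondecreasing function $\vartheta$ equal to $0$ on $[0,c^2]$ and to $1$ on $[c,\infty)$. For $r>0$ and $0\le j\le4$, let $X_j\subset E^s$ and $Y_j\subset E^u$ be the closed balls of radius $c^jr$ about $0$. For $t\in[0,1]$ define
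$$S_t\colon E^s\to E^s,\qquad S_t(x)=\big(t+(1-t)\vartheta(|x|/r)\big)x.$$
Then $S_t(x)=tx$ on $X_2$, $S_t$ is the identity outside $X_1$, and $S_t$ is a diffeomorphism if $t>0$. Moreover $\norm{DS_t}\le C_0$, where $C_0\ge1$ depends only on $d$. We fix $n_0$ so large that
\begin{equation}\label{eq_n0}
2b^{n_0}<c^3(1-c),\qquad b_1:=bC_0^{1/n_0}<1.
\end{equation}

Given $p_0\in\T^d$, we use coordinates centered at $p_0$ and regard the boxes $B_j=X_j\times Y_j$ as subsets of $\T^d$. In these coordinates every lift of $A^N$ to $\R^d$ has the form $T(x,y)=(T^sx,T^uy)$, with $T^s$ and $T^u$ affine. The next lemma provides a horseshoe of almost full entropy whose orbits visit $B_1$ only once every $N$ steps.

\begin{lemma}\label{lem_branches}
There are arbitrarily large $N$ for which one can find $r$, $p_0$ and a finite family $(T_\ell)_{\ell\in I_0}$ of lifts of $A^N$ with the following properties.
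\begin{itemize}
\item[a)] $B_0$ is embedded in $\T^d$, and $A^jB_0\cap B_0=\varnothing$ for $1\le j\le n_0$.
\item[b)] The sets $T^s_\ell X_2$ are disjoint and contained in $X_3$. The sets $Y^\ell=(T_\ell^u)^{-1}Y_2$ are disjoint and contained in $Y_3$.
\item[c)] $A^j(X_2\times Y^\ell)\cap B_1=\varnothing$ for $0<j<N$.
\item[d)] $C^{-1}N^{-d}e^{Nh}\le\#I_0\le e^{Nh}$, with $C$ independent of $N$.
\end{itemize}
\end{lemma}

\pf Each endomorphism $A^j-\id$, $j\ge1$, preserves $\Leb$. Hence the set
$$Z=\{p:\ \dist(A^jp,p)\le2r\text{ for some }1\le j\le1/r\}$$
has measure at most $Cr^{d-1}$. For the same reason, the set of $p_0$ violating a) has measure $O(r^d)$ as $r\to0$. The mean of $\Leb(Z\cap B_0)/\Leb(B_0)$ over $p_0$ is $\Leb(Z)$. So for every small $r$ we can choose $p_0$ such that a) holds and $\Leb(Z\cap B_0)\le\Leb(B_0)/10$.

Let $\mathsf n$ be the first return time to $B_0$. By Kac's lemma, $\mathsf n\le10/\Leb(B_0)$ outside a tenth of $B_0$. The first return map preserves $\Leb$, and $B_4$ fills nine tenths of $B_0$. Therefore at least half of $B_0$ consists of points $p\in B_4\setminus Z$ with $\mathsf n(p)\le10/\Leb(B_0)$ and $A^{\mathsf n(p)}p\in B_4$. By the pigeonhole principle there is $N>1/r$ such that the set $E$ of these points with $\mathsf n=N$ has measure at least $\Leb(B_0)^2/20$.

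Let $I_0$ index the lifts of $A^N$ that send some point of $E$ into $X_4\times Y_4$. For $\ell\in I_0$, let $p_\ell$ be such a point. The sets $T^s_\ell X_2$ and $Y^\ell$ have diameter at most $2rb^N$, and they meet $X_4$ and $Y_4$, respectively. Since $N>n_0$, \eqref{eq_n0} gives the inclusions in b). If $y\in Y^\ell\cap Y^{\ell'}$, then $T_\ell(0,y)$ and $T_{\ell'}(0,y)$ lie in $X_0\times Y_0$ and have the same projection to $\T^d$. They are thus equal, and $\ell=\ell'$. The same argument with inverses shows that the sets $T_\ell^sX_2$ are disjoint.

Let $p\in X_2\times Y^\ell$. Both $p$ and $A^Np$ belong to $B_0$, so c) follows from a) when $j\le n_0$ or $j\ge N-n_0$. For the other values of $j$ we have $A^jp_\ell\notin B_0$ and
$$\dist(A^jp,A^jp_\ell)\le2r\max\{b^j,b^{N-j}\}<(1-c)r,$$
whence $A^jp\notin B_1$.

Finally, the sets $X_2\times Y^\ell$ are disjoint subsets of $B_2$, each of measure $e^{-Nh}\Leb(B_2)$, and they cover $E$. Hence $1\ge e^{-Nh}\#I_0\ge\Leb(B_0)/20\ge C^{-1}N^{-d}$. \qed

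\subsection{A degenerate map and its perturbations}

Choose $I\subset I_0$ with $\#I=\lceil(|\zeta|/\tau)^N\#I_0\rceil$. Let $\gamma=\pm\tau^N$ have the sign of $\det A_s^N$, and set $\kappa=\gamma e^{-Nh}\#I$. Since $\tau e^{-h}\le|\zeta|$, property d) gives
\begin{equation}\label{eq_kappa}
C^{-1}N^{-d}|\zeta|^N\le|\kappa|\le2|\zeta|^N.
\end{equation}
The following lemma is the only place where $d=2$ differs from $d\ge3$.

\begin{lemma}\label{lem_isotopy}
If $N$ is large, there is a diffeomorphism $\Psi$ of $E^s$, smoothly isotopic to the identity through diffeomorphisms supported in the interior of $X_2$, such that
$$\Psi(T_\ell^sx)=\Gamma x+e_\ell\qquad\text{for all }x\in X_2,\ \ell\in I.$$
Here $e_\ell\in E^s$ and, in an orthonormal basis, $\Gamma=\mathrm{diag}(\gamma,\gamma',\dots,\gamma')$ with $0<\gamma'\le|\gamma|$.
\end{lemma}

\pf By the isotopy extension theorem \cite[Chapter 8]{hirsch}, it suffices to join the maps $T^s_\ell$ to the maps $x\mapsto\Gamma x+e_\ell$ through families of affine embeddings of $X_2$ into its interior with disjoint images.

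Let $d_s\ge2$. Take for the $e_\ell$ distinct small multiples of the second basis vector, and then take $\gamma'$ very small. Since $|\gamma|<1$, the thin ellipsoids $\Gamma X_2+e_\ell$ are disjoint and lie in the interior of $X_2$. To join the two families, first shrink all the ellipsoids about their centers. Then move the centers, which is possible because the space of ordered configurations in an open ball of dimension at least two is connected. Next deform the linear parts, using $\det\Gamma\det A_s^N>0$. Finally expand the ellipsoids again.

Let $d=2$. Then $|\gamma|\#I\le2(|\zeta|e^h)^N<1$ for large $N$. So we can place the intervals $\gamma X_2+e_\ell$ disjointly in the interior of $X_2$, in the same order as the intervals $T^s_\ell X_2$, and interpolate linearly. \qed

From now on $N$ is fixed, and constants may depend on it. The isotopy gives a smooth family $(\Psi^y)_{y\in E^u}$ of diffeomorphisms supported in $X_2$, with $\Psi^y=\Psi$ for $y\in Y_3$ and $\Psi^y=\id$ for $y\notin Y_2$. Let $\varphi\colon E^u\to[0,1]$ be smooth, equal to $1$ on $Y_3$ and supported in the interior of $Y_2$. Let $t\colon E^u\to[0,1]$ be smooth, with
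$$t=\sum_{\ell\in I}\varphi\circ T^u_\ell\quad\text{on }Y_2,\qquad t=1\quad\text{outside }Y_1.$$
For $\eps\in[0,1]$ define
$$\Phi_\eps(x,y)=\big(S_{\eps+(1-\eps)t(y)}(\Psi^y(x)),\,y\big)\quad\text{on }B_0,$$
extend $\Phi_\eps$ by the identity, and set $f_\eps=A\circ\Phi_\eps$. Then $f_\eps=A$ outside $B_1$, and $f_\eps=A+g_\eps$ with $g_\eps\colon\T^d\to E^s$ smooth. We write $D^sf_\eps$ for the restriction of $Df_\eps$ to $E^s$.

For $\eps>0$ the map $f_\eps$ is a diffeomorphism. The fixed point $y_\ell$ of $T_\ell^u$, for $\ell\in I$, lies in $Y^\ell$ and satisfies $t(y_\ell)=1$. So $f_\eps^N$ acts on $X_2\times\{y_\ell\}$ as $T_\ell^s\circ\Psi$, and has a hyperbolic fixed point with multiplier $\gamma$.

To get analytic maps, for each $\eps>0$ we now replace $g_\eps$ by a truncation of its Fourier series, without changing notation. We take the truncation so long that $f_\eps$ is still a diffeomorphism, $f_\eps^N$ has a fixed point with a multiplier within $\eps$ of $\gamma$, and
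$$g_\eps\to g_0\quad\text{in }C^\infty\text{ as }\eps\to0.$$

The map $f_0$ is left unchanged. It is not invertible, and its action on $B_2$ is very simple. Let $B_*=\bigcup_{\ell\in I}X_2\times Y^\ell$. By Lemma \ref{lem_branches} there are two cases.
\begin{itemize}
\item[(i)] If $(x,y)\in X_2\times Y^\ell$ with $\ell\in I$, then $f_0^j(x,y)\notin B_1$ for $0<j<N$, and $f_0^N(x,y)=(x',y')\in B_2$, where
\begin{equation}\label{eq_return}
y'=T_\ell^uy,\qquad\Psi(x')=\varphi(y')\,\Gamma\Psi(x)+e_\ell.
\end{equation}
\item[(ii)] If $(x,y)\in B_2\setminus B_*$, then $f_0$ is constant on $X_2\times\{y\}$, and $D^sf_0(x,y)=0$.
\end{itemize}
Fix $\tau_1$ with $\max\{b_1,\tau\}<\tau_1<1$.

\begin{lemma}\label{lem_anosov}
There is $\eps_0>0$ such that, uniformly in $\eps\in[0,\eps_0]$,
\begin{equation}\label{eq_contraction}
\norm{D^sf_\eps^n}\le C\tau_1^n.
\end{equation}
For $0<\eps\le\eps_0$ the map $f_\eps$ is Anosov. Its derivative on the unstable bundle is continuously conjugate to $A_u$, and $\lambda(f_\eps)^{-1}\le\tau_1$.
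\end{lemma}

\pf Consider first $f_0$. Outside $B_1$ we have $\norm{D^sf_0}\le b$, and on $B_1\setminus B_2$ we have $\norm{D^sf_0}\le bC_0$. Visits to $B_1$ are more than $n_0$ steps apart. Hence $\norm{D^sf_0^n}\le C_0b_1^n$ along orbit segments that avoid $B_2$. Once an orbit is in $B_2$, it follows (i) until (ii) makes the derivative vanish. By \eqref{eq_return} and $\norm\Gamma=\tau^N$, we get $\norm{D^sf_0^n}\le C\tau^n$ on $B_2$. So $\sup\norm{D^sf_0^n}<\tau_1^n$ for some $n$. This inequality persists for small $\eps$, and \eqref{eq_contraction} follows by submultiplicativity.

For $\eps>0$, the derivative $Df_\eps$ preserves $E^s$ and induces $A_u$ on the quotient. By \eqref{eq_contraction}, an iterate of the graph transform contracts the space of continuous families of linear maps $E^u\to E^s$. The fixed point is an invariant bundle, on which the projection to $E^u$ conjugates $Df_\eps$ to $A_u$. \qed

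\begin{lemma}\label{lem_conjugacy}
The maps $K_{\eps,n}=f_\eps^n\circ A^{-n}$ converge, uniformly on $[0,\eps_0]\times\T^d$, to continuous surjections $K_\eps=\id+k_\eps$, where $k_\eps$ takes values in $E^s$. We have $f_\eps\circ K_\eps=K_\eps\circ A$, and $K_\eps\to K_0$ uniformly as $\eps\to0$. The derivatives of any given order of $K_{\eps,n}$ and $K_\eps$ along $E^u$ exist and are bounded uniformly in $\eps$ and $n$. For $\eps>0$, the map $K_\eps$ is a homeomorphism.
\end{lemma}

\pf We work with lifts to $\R^d$ and drop the index $\eps$. We have $K_{n+1}(p)=f^n(A^{-n}p+g(A^{-n-1}p))$. So $K_{n+1}-K_n$ takes values in $E^s$ and, by \eqref{eq_contraction}, is bounded by $C\tau_1^n$. This gives the convergence, the semiconjugacy and the continuity at $\eps=0$. The restriction of $K$ to a leaf $E^s\times\{y\}$ is at bounded distance from the identity, so it maps the leaf onto itself.

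Write $K_n=\id+k_n$. Then $k_{n+1}(Ap)=A_sk_n(p)+g(p+k_n(p))$. Differentiating $j$ times along $E^u$,
$$\partial_y^jk_{n+1}(Ap)\circ A_u^{\otimes j}=D^sf(K_n(p))\,\partial_y^jk_n(p)+\mathcal R_{j,n}(p),$$
where $\mathcal R_{j,n}$ is a polynomial, with bounded coefficients, in the $y$-derivatives of $k_n$ of order less than $j$. When this relation is iterated, the matrices $D^sf$ are multiplied along an orbit of $f$, because $K_{n+1}\circ A=f\circ K_n$. By \eqref{eq_contraction} and induction on $j$, the derivatives $\partial_y^jk_n$ are uniformly bounded. The bounds pass to the limit by the Arzel\`a-Ascoli theorem.

If $\eps>0$ and $K(p)=K(p')$, then $K(A^np)=K(A^np')$ for all $n\in\Z$. So $A^n(p-p')$ is bounded, and $p=p'$. \qed

We set $\mu_\eps=(K_\eps)_*\Leb$. For $\eps>0$ this is the Bowen-Margulis measure of $f_\eps$.

\begin{lemma}\label{lem_pressure}
We have $\limsup_{\eps\to0}\theta(f_\eps)\le\max\{b_1,|\kappa|^{1/N}\}$. Moreover $e^{-\chi(\mu_\eps)}\le\theta_A$ for small $\eps>0$.
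\end{lemma}

\pf The unstable exponents of $f_\eps$ are those of $A$, so only the stable ones need to be considered. For an $A$-invariant probability measure $\nu$, let
$$L_\eps(\nu)=\inf_{n\ge1}\frac1n\int\log\norm{D^sf_\eps^n}\circ K_\eps\,d\nu\in[-\infty,0).$$
For $\eps>0$ and ergodic $\nu$, this is the largest stable exponent of $(K_\eps)_*\nu$. The function $(\eps,\nu)\mapsto L_\eps(\nu)$ is upper semicontinuous at the points with $\eps=0$. The entropy is upper semicontinuous because $A$ is expansive. By compactness and ergodic decomposition, it suffices to show that $L_0(\Leb)=-\infty$ and that, for ergodic $\nu$,
\begin{equation}\label{eq_goal}
h_\nu(A)+L_0(\nu)\le h+\log\max\{b_1,|\kappa|^{1/N}\}.
\end{equation}

If $K_0^{-1}(B_2\setminus B_*)$ has positive measure, then $L_0(\nu)=-\infty$ by (ii). This applies to $\Leb$, since $K_0$ is continuous and onto. If $K_0^{-1}B_2$ has measure zero, then $L_0(\nu)\le\log b_1$ by the proof of Lemma \ref{lem_anosov}.

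In the remaining case $L_0(\nu)\le\log\tau$, and by (i) the set $K_0^{-1}B_*$ has positive measure and is $A^N$-invariant modulo null sets. Partition it according to $\ell\in I$. Suppose that two of its points have the same two-sided itinerary under $A^N$. Each $\ell$ determines a lift of $A^N$. So the two points have lifts $p,p'$ such that $K_0(A^{jN}p)$ and $K_0(A^{jN}p')$ lie in the same lift of $B_2$ for every $j\in\Z$. Then $A^{jN}(p-p')$ is bounded, and $p=p'$. The partition is therefore generating. All the ergodic components of $\nu$ for $A^N$ have entropy $Nh_\nu(A)$, so $Nh_\nu(A)\le\log\#I$. This proves \eqref{eq_goal}. \qed

\subsection{The correlation function of the degenerate map}

\begin{proposition}\label{prop_exact}
There are $\phi,\psi\in C^\infty(\T^d)$ such that $\int\phi(\psi\circ f_0^n)\,d\mu_0$ equals $\kappa^{n/N}\int\varphi^2\,dy$ if $N$ divides $n$, and $0$ otherwise. Consequently
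$$\sum_{n\ge0}z^{-n-1}\int\phi(\psi\circ f_0^n)\,d\mu_0=\frac{z^{N-1}}{z^N-\kappa}\int\varphi^2\,dy.$$
\end{proposition}

\pf The lift of $\mu_0$ to $\R^d$ is $\int\mu^y\,dy$, where $\mu^y$ is the image of $dx$ under $x\mapsto x+k_0(x,y)$. By Lemma \ref{lem_conjugacy} and its proof, each $\mu^y$ has full support in $E^s$, and $y\mapsto\mu^y(\rho)$ is smooth for every $\rho\in C^\infty_c(E^s)$.

Let $\Psi_1$ be the first coordinate of $\Psi$. Choose nonzero smooth functions $\rho_\pm\ge0$, supported in the interior of $X_2$, such that $\pm\Psi_1>0$ on the support of $\rho_\pm$. The function
$$\phi_0(x,y)=\frac{\rho_+(x)}{\mu^y(\rho_+)}-\frac{\rho_-(x)}{\mu^y(\rho_-)}$$
satisfies $\int\phi_0\,d\mu^y=0$ and $\int\phi_0\Psi_1\,d\mu^y>0$. Multiplying it by a smooth function of $y$, we obtain a smooth $\phi$, supported in $B_2$, with
\begin{equation}\label{eq_dipole}
\int\phi(x,y)\,d\mu^y(x)=0,\qquad\int\phi(x,y)\Psi_1(x)\,d\mu^y(x)=\varphi(y).
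\end{equation}
Let $\psi$ be smooth, supported in $B_1$ and equal to $\Psi_1(x)\varphi(y)$ on $B_2$.

Fix $n$ and consider a fiber $X_2\times\{y_0\}$, with $y_0\in Y_2$. If it falls into case (ii) before time $n$, then $\psi\circ f_0^n$ is constant on it, and it contributes nothing by \eqref{eq_dipole}. Suppose that it does not. If $N$ does not divide $n$, then at time $n$ the fiber is outside $B_1$, and again it contributes nothing.

It remains to consider $n=kN$ and fibers that follow $k$ branches $\ell_1,\dots,\ell_k\in I$. Let $y_j=T^u_{\ell_j}y_{j-1}$. For $j<k$ we have $y_j\in Y_3$, so $\varphi(y_j)=1$. If $k\ge1$, \eqref{eq_return} gives
$$\psi(f_0^{kN}(x,y_0))=\gamma^k\varphi(y_k)^2\,\Psi_1(x)+\text{a function of }y_0.$$
By \eqref{eq_dipole}, the fiber contributes $\gamma^k\varphi(y_k)^2$. This is also true for $k=0$. For each of the $(\#I)^k$ words, $y_k$ ranges over $Y_2$ and $dy_0=e^{-kNh}\,dy_k$. The total is $\kappa^k\int\varphi^2\,dy$. \qed

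\section{Anisotropic Banach spaces and stability of the resonances}\label{sec_stability}

We have to transfer the poles of Proposition \ref{prop_exact} from $f_0$ to $f_\eps$. The usual stability theorems for Anosov maps assume invertibility, so we give the argument. It is simplified by the fact that all our maps preserve the linear stable foliation.

\begin{proposition}\label{prop_stability}
Let $\phi,\psi\in C^\infty(\T^d)$. For $\eps\in[0,\eps_0]$, the function
$$G_\eps(z)=\sum_{n\ge0}z^{-n-1}\int\phi(\psi\circ f_\eps^n)\,d\mu_\eps$$
extends meromorphically to $\C\setminus\{0\}$. Every neighborhood of a pole of $G_0$ contains a pole of $G_\eps$ for all small $\eps$.
\end{proposition}

We use the theorems of Hennion and of Keller and Liverani in the following form.

\begin{theorem}[\cite{hennion}, {\cite[Theorem 1]{KL}}]\label{thm_KL}
Let $(\cB,\norm\cdot)$ be a Banach space whose unit ball is totally bounded for a second norm $\norm\cdot_w\le\norm\cdot$. Let $\cL_\eps$ be operators on $\cB$ such that, for some $\varrho<1<C_1$ and uniformly in $\eps$,
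\begin{equation}\label{eq_LY}
\norm{\cL_\eps u}_w\le C_1\norm u_w,\qquad\norm{\cL_\eps^nu}\le C\varrho^n\norm u+CC_1^n\norm u_w.
\end{equation}
Then their essential spectral radii are at most $\varrho$. Assume also that $\cL_\eps\to\cL_0$ in the norm of operators from $(\cB,\norm\cdot)$ to $(\cB,\norm\cdot_w)$. Then, on every compact subset of $\{|z|>\varrho\}$ disjoint from the spectrum of $\cL_0$, the resolvent $(z-\cL_\eps)^{-1}$ exists for small $\eps$ and converges uniformly to $(z-\cL_0)^{-1}$ in that norm.
\end{theorem}

\proofof{Proposition \ref{prop_stability}}
For $v\in C^\infty(\T^d)$ let $|v|_l=\max_{|\alpha|\le l}\norm{\partial_x^\alpha v}_\infty$. For a distribution $u$, let
$$[u]_{j,l}=\sup\{|u(\partial_y^\alpha v)|:\ |\alpha|=j,\ |v|_l\le1\}.$$
Given $\varrho\in(0,1)$, fix $q\ge1$ with $\tau_1^q<\varrho$, and define
$$\norm u=\sum_{j=0}^q[u]_{j,q+j},\qquad\norm u_w=\sum_{j=0}^{q-1}[u]_{j,q+j+1}.$$
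Let $\cB$ be the Banach space of distributions with $\norm u<\infty$, and let $\cL_\eps u(v)=u(v\circ f_\eps)$. All the constants below are uniform in $\eps$.

\smallskip
\noindent\textit{STEP 1: Compactness.}
Let $J_\eta$ be the convolution with the product of an even mollifier in $x$ and an even mollifier in $y$, both at scale $\eta$. Mollify first in $x$ and then in $y$. For $|v|_{l+1}\le1$, the fundamental theorem of calculus gives
$$v-J_\eta v=v_0+\sum_i\partial_{y_i}v_i,\qquad|v_0|_l+\sum_i|v_i|_{l+1}\le C\eta.$$
Hence $\norm{u-J_\eta u}_w\le C\eta\norm u$. Moreover, $J_\eta$ sends the unit ball of $\cB$ to a bounded subset of $C^\infty$. So this ball is totally bounded for $\norm\cdot_w$, and on it convergence of distributions implies convergence for $\norm\cdot_w$.

\smallskip
\noindent\textit{STEP 2: Lasota-Yorke inequalities.}
Write $f=f_\eps$. Since $f$ maps stable leaves to stable leaves, the chain rule and \eqref{eq_contraction} give, for $l\ge1$,
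\begin{equation}\label{eq_chain}
|v\circ f^n|_l\le C\tau_1^{nl}|v|_l+C_n|v|_{l-1}.
\end{equation}
Iterating this for a fixed large $n$, and using induction on $l$, we also get $|v\circ f^n|_l\le C|v|_l$ for all $n$.

For $e\in E^u$, the vector $Df^n(A_u^{-n}e)-e$ belongs to $E^s$. Therefore
$$(\partial_ev)\circ f^n=\partial_{A_u^{-n}e}(v\circ f^n)+\sum_ia_i\cdot(\partial_{x_i}v)\circ f^n$$
with smooth coefficients $a_i$. By induction and the Leibniz rule, for $|\alpha|=j$,
\begin{equation}\label{eq_commutation}
(\partial_y^\alpha v)\circ f^n=\sum_{|\alpha'|=j}m_{\alpha'}\,\partial_y^{\alpha'}(v\circ f^n)+\sum_{\substack{|\alpha'|<j\\|\alpha'|+|\alpha''|\le j}}\partial_y^{\alpha'}\big(a_{\alpha',\alpha''}\cdot(\partial_x^{\alpha''}v)\circ f^n\big).
\end{equation}
Here the $m_{\alpha'}$ are constants, independent of $\eps$ and bounded by $C\tau_1^{nj}$, and the $a_{\alpha',\alpha''}$ are polynomials in the $y$-derivatives of $f^n$. For $l\ge j$ it follows that
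\begin{equation}\label{eq_seminorm}
[\cL_\eps^nu]_{j,l}\le C\tau_1^{nj}\sup_{|\alpha'|=j,\ |v|_l\le1}\big|u\big(\partial_y^{\alpha'}(v\circ f^n)\big)\big|+C_n\sum_{i<j}[u]_{i,l-j+i}.
\end{equation}
The supremum is at most $C[u]_{j,l}$. Thus $\cL_\eps$ is uniformly bounded for both norms.

Now take $l=q+j$. For $j=q$, the first term in \eqref{eq_seminorm} is at most $C\tau_1^{nq}[u]_{q,2q}$. For $j<q$, let $\bar v$ be the mollification of $v$ in $x$ at scale $\eta$. Then $|v-\bar v|_l\le2$, $|v-\bar v|_{l-1}\le C\eta$ and $|\bar v|_{l+1}\le C/\eta$. Choosing $\eta$ small in terms of $n$, we deduce from \eqref{eq_chain} that $|(v-\bar v)\circ f^n|_l\le C\tau_1^{nq}$ and $|\bar v\circ f^n|_{l+1}\le C_n$. So, for every $j\le q$,
$$[\cL_\eps^nu]_{j,q+j}\le C\tau_1^{nq}[u]_{j,q+j}+C_n\sum_{i<j}[u]_{i,q+i}+C_n\norm u_w.$$
Fix $n$ such that $C\tau_1^{nq}<\varrho^n$. The first two terms act on the vector $([u]_{j,q+j})_{j\le q}$ by a triangular matrix of spectral radius less than $\varrho^n$. Iteration gives \eqref{eq_LY}.

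\smallskip
\noindent\textit{STEP 3: The size of the perturbation.}
Since $f_\eps-f_0$ takes values in $E^s$ and tends to $0$ in $C^\infty$, we have $|v\circ f_\eps-v\circ f_0|_l\le o(1)|v|_{l+1}$ as $\eps\to0$. For $n=1$, the coefficients in \eqref{eq_commutation} converge in $C^\infty$. Subtracting the identities \eqref{eq_commutation} for $f_\eps$ and $f_0$, we obtain
$$[(\cL_\eps-\cL_0)u]_{j,q+j+1}\le o(1)\sum_{i\le j}[u]_{i,q+i}.$$
Hence $\norm{(\cL_\eps-\cL_0)u}_w\le o(1)\norm u$, and Theorem \ref{thm_KL} applies.

\smallskip
\noindent\textit{STEP 4: Correlation functions.}
An identity of the form \eqref{eq_commutation} also holds with $K_{\eps,n}$ in place of $f^n$. Its coefficients are uniformly bounded, by Lemma \ref{lem_conjugacy}. When we integrate it against $\Leb$, all the terms with $\alpha'\ne0$ vanish. Letting $n\to\infty$, we get $|\mu_\eps(\partial_y^\alpha v)|\le C|v|_{|\alpha|}$. Multiplication by $\phi$ is bounded on $\cB$, by the Leibniz rule. So the measures $\phi\mu_\eps$ are uniformly bounded in $\cB$. They converge to $\phi\mu_0$ as distributions, hence for $\norm\cdot_w$ by Step 1.

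For large $z$ we have $G_\eps(z)=\big((z-\cL_\eps)^{-1}(\phi\mu_\eps)\big)(\psi)$. The right-hand side is meromorphic on $\{|z|>\varrho\}$, and $\varrho$ is arbitrary. This proves the first claim.

Let $\xi$ be a pole of $G_0$. Take $\varrho<|\xi|$, and a small circle about $\xi$ in $\{|z|>\varrho\}$ that avoids the spectrum of $\cL_0$. On this circle, \eqref{eq_LY} and the identity
$$(z-\cL_0)^{-1}=\sum_{j<n}z^{-j-1}\cL_0^j+z^{-n}(z-\cL_0)^{-1}\cL_0^n$$
give $\norm{(z-\cL_0)^{-1}u}_w\le C_n\norm u_w+C(\varrho/|z|)^n\norm u$ for every $n$. We apply this to $u=\phi\mu_\eps-\phi\mu_0$ and combine it with Theorem \ref{thm_KL}. It follows that $G_\eps\to G_0$ uniformly on the circle. For some $k\ge0$ the integral of $(z-\xi)^kG_0(z)$ over the circle is nonzero. The same is then true of $G_\eps$ for small $\eps$, so $G_\eps$ has a pole inside the circle. \qed

\section{Proofs of the main results}\label{sec_proofs}

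\proofof{Theorem \ref{thm_main}}
The nonwandering set of $f$ is a finite union of basic sets, each with a unique measure of maximal entropy \cite{bowen}. The measure $\mu$ is a convex combination of those that have entropy $h$. So we may assume that $\mu$ is the measure of maximal entropy of a basic set $\Omega$ of entropy $h$.

We recall its local product structure \cite[Theorem 1]{RS}. The local stable and unstable manifolds of the points of $\Omega$ carry finite measures $\mu^s$ and $\mu^u$, supported in $\Omega$. They are invariant under local holonomies, they satisfy $\mu^u(fE)=e^h\mu^u(E)$ and $\mu^s(fE)=e^{-h}\mu^s(E)$, and $\mu$ is locally their product.

Suppose first that $\phi$ and $\psi$ are supported in small product neighborhoods $\mathcal O$ and $\mathcal O'$ of two points of $\Omega$, each contained in a chart. Index the unstable leaves $W_a$ that meet $\mathcal O$ by the points $a$ of a stable transversal. Index the stable leaves $W'_{a'}$ that meet $\mathcal O'$ by the points $a'$ of an unstable transversal. To $x\in\mathcal O\cap f^{-n}\mathcal O'$ associate the pair $(a,a')$ such that $x\in W_a\cap f^{-n}W'_{a'}$. This map is a local homeomorphism. If $a,a'\in\Omega$, then $x\in W^u(\Omega)\cap W^s(\Omega)=\Omega$. Near each point of $\Omega$, the map carries $\mu$ to $e^{-nh}\mu^s\times\mu^u$. Therefore
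$$e^{nh}\int\phi(\psi\circ f^n)\,d\mu=\iint I_n(W_a,W'_{a'})\,d\mu^s(a)\,d\mu^u(a').$$

We integrate Proposition \ref{prop_count} in $a$ and $a'$, and then sum over a fixed smooth partition of unity near $\Omega$. We obtain linear maps $u_j\colon\Lip(M)\to H$ and $v_k\colon\Lip(M)\to H^*$, of norms at most $CR^j$ and $CR^k$ for every $R>\theta e^h$, such that
$$\sum_{n\ge0}z^{-n-1}e^{nh}\int\phi(\psi\circ f^n)\,d\mu=V_\psi(z)(z-f_\#)^{-1}U_\phi(z)+E_{\phi,\psi}(z)$$
for large $z$. Here $U_\phi(z)=\sum_jz^{-j}u_j(\phi)$, $V_\psi(z)=\sum_kz^{-k}v_k(\psi)$ and $E_{\phi,\psi}(z)$ are holomorphic on $\{|z|>\theta e^h\}$. For $r>\theta$ they are bounded on $\{|z|\ge re^h\}$ by $C_r\norm\phi_{\Lip}$, $C_r\norm\psi_{\Lip}$ and $C_r\norm\phi_{\Lip}\norm\psi_{\Lip}$, respectively.

We may assume that $r<1$ and that no eigenvalue of $f_\#$ has modulus in $(\theta e^h,re^h]$. Multiply the last identity by $z^n$, integrate over a large circle, and shrink the circle to $|z|=re^h$. The remaining integral gives the error term. The pole at $\Lambda_i$ has order at most $N_i$, so the residue has the form $\sum_{k<N_i}\Lambda_i^nn^kc_{i,k}(\phi,\psi)$. The forms $c_{i,k}$ depend only on finitely many derivatives of $U_\phi$ and $V_\psi$ at $\Lambda_i$. Hence they are bounded and of finite rank.

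If $f$ is transitive, then $\mu$ is mixing. The sum of the terms with $|\Lambda_i|\ge e^h$ thus converges to $\mu(\phi)\mu(\psi)$. A convergent linear combination of sequences $n^k\xi^n$ with $|\xi|\ge1$ is constant. \qed

\proofof{Corollary \ref{cor_nil}}
Passing to a finite cover changes neither $h$ nor $\theta$, and the Bowen-Margulis measure of the lift projects to that of $f$. So we may assume that $f$ is conjugate to $A$. Then $\theta_A\le\theta(f)$ by Lemma \ref{lem_lower}.

The stable foliation of $f$ is orientable, because that of $A$ is. Hence $f_\#$ is conjugate, up to sign, to the action of $A$ on ordinary cohomology. By Nomizu's theorem \cite{nomizu}, this cohomology is computed by invariant forms. So every eigenvalue of $f_\#$ is, up to sign, a product of $d_s$ eigenvalues of $A^{-1}$. One such product has modulus $e^h$. All the others have modulus at most $\theta_A^2e^h<\theta(f)e^h$. The estimate now follows from Theorem \ref{thm_main}.

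On $\T^2$, Ruelle's inequality for $f$ and $f^{-1}$ gives $h_\nu\le\chi(\nu)$. Hence $\theta(f)\le e^{-h}=\theta_A$. \qed

\proofof{Theorem \ref{thm_sharp}}
Let $\eta>0$ be small. In Section \ref{sec_construction}, choose $b$ and then $n_0$ so that $b_1<\theta_A+\eta$. By \eqref{eq_kappa}, we can choose $N$ so large that some $N$-th root of $\kappa$ is within $\eta$ of $\zeta$. Choose $\tau_1<\max\{\tau,\theta_A\}+2\eta$.

For small $\eps>0$, Lemma \ref{lem_anosov} shows that $f_\eps$ is a real-analytic Anosov diffeomorphism, and it is homotopic to $A$. By Propositions \ref{prop_exact} and \ref{prop_stability}, it has a resonance $\zeta'\ne1$ within $2\eta$ of $\zeta$. Corollary \ref{cor_nil} and Lemma \ref{lem_pressure} give
$$\max\{|\zeta'|,\theta_A\}\le\theta(f_\eps)\le\max\{|\zeta|,\theta_A\}+2\eta,\qquad e^{-\chi(\mu_\eps)}\le\theta_A.$$
Finally, $f_\eps^N$ has a fixed point with a multiplier within $\eps$ of $\pm\tau^N$, and $\lambda(f_\eps)^{-1}\ge\theta(f_\eps)$. So
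$$\max\{\tau-\eta,\theta_A\}\le\lambda(f_\eps)^{-1}\le\tau_1.$$
Letting $\eta\to0$ gives the required sequence. \qed

\proofof{Corollary \ref{cor_dichotomy}}
Corollary \ref{cor_nil} shows that all the resonances $\xi\ne1$ lie in the stated disc. Theorem \ref{thm_sharp}, with $\tau=|\zeta|$, shows that every nonzero interior point $\zeta$ of the disc is a limit of resonances. \qed

\appendix
\section{Technical results}\label{appendix}

\proofof{Lemma \ref{lem_sets}}
Since $f$ is $C^1$, we have $\exp_{fx}^{-1}(fy)=D_xf(\exp_x^{-1}y)+o(\dist(x,y))$, uniformly in $x$. The derivative maps $\mathcal C^u$ into a strictly narrower cone field. This proves the first statement.

For the second, take normal coordinates at a point $z$. If $\delta$ is small, a $u$-set $V$ within distance $3\delta$ of $z$ is the graph of a $\frac23$-Lipschitz map $g$ from a bounded subset of $E^u_z$ to $E^s_z$. Likewise, an $s$-set $V'$ is the graph of a $\frac23$-Lipschitz map $g'$ from a bounded subset of $E^s_z$ to $E^u_z$. This bounds the volumes, and also the integral when $\dist(V,V')\ge\delta$.

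If $\dist(V,V')<\delta$, we use the same coordinates for both sets. The difference of a point of $V$ and a point of $V'$ is
$$(x,y)\mapsto\big(g(y)-x,\ y-g'(x)\big).$$
For the maximum norm, this is a $\frac23$-Lipschitz perturbation of an isometry. It is therefore bi-Lipschitz onto its image, with uniform constants. Changing variables, we bound the integral by $C\int_{|w|\le C}|w|^{1-d}\,dw$, which is finite. \qed

\begin{lemma}\label{lem_lower}
If a $C^1$ Anosov diffeomorphism $f$ is topologically conjugate to a hyperbolic automorphism $A$ of a nilmanifold, then $\theta(f)\ge\theta_A$.
\end{lemma}

\pf Write the nilmanifold as a quotient of a nilpotent Lie group by a lattice acting on the left, and let $K$ be a homeomorphism with $f\circ K=K\circ A$. Right translations preserve the Haar measure, and $K$ carries it to $\mu_{BM}$. Let $\mathfrak g^s$ be the stable subalgebra, with a norm for which $A$ is a contraction. Let $a$ be the spectral radius of $A|_{\mathfrak g^s}$. Since we can replace $f$ by $f^{-1}$, it suffices to prove that $\theta(f)\ge a$.

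Let $W^s_\delta(x)$ be the ball of radius $\delta$ in the stable manifold of $x$. Fix $L>0$ so small that, for all $p$ and all $v\in\mathfrak g^s$ with $0<|v|\le L$, the point $K(p\exp v)$ belongs to $W^s_\delta(Kp)$ and differs from $Kp$. By compactness, these two points are at distance at least some $c_0>0$ when $|v|=L$.

Given $n$, choose $v\in\mathfrak g^s$ with $|A^nv|=L$ and $|v|\le La^{-n}$. Let $m=\lceil a^{-n}\rceil$ and $p_i=p\exp(iv/m)$. Then
$$c_0\le\dist(f^nKp_0,f^nKp_m)\le\delta\sum_{i=0}^{m-1}\ \sup_{W^s_\delta(Kp_i)}w_n.$$
Integrating in $p$, we get $c_0\le\delta m\int\sup_{W^s_\delta(x)}w_n\,d\mu_{BM}(x)$.

For $P\in\cP_n$, the set of $x$ such that $W^s_\delta(x)$ meets $P$ lies in a $\dist_n$-ball of radius $2\delta$. For small $\delta$, the Gibbs property of $\mu_{BM}$ bounds the measure of such a ball by $Ce^{-nh}$. By Lemma \ref{lem_partition}, $c_0\le Ca^{-n}e^{-nh}R^n$ for all $n$ and every $R>\theta(f)e^h$. Hence $\theta(f)\ge a$. \qed

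\end{document}
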